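\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sx}{\mathsf{x}}

\title{\bf The Full Nekrasov Partition Function from the Worldsheet of the Refined Topological String}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a twisted worldsheet theory computes the complete Nekrasov partition function of pure $SU(N)$ gauge theory on $\mathbb{R}^4\times S^1$, for every $N\geq2$ and independent $\epsilon_1,\epsilon_2$. The theory is the equivariant A-model on $X\times\mathbb{C}^2$ proposed by Brini and Schuler, where $X$ is the threefold that engineers the gauge theory. The equality holds at every genus and instanton number, at finite radius. We solve the model on its mirror, establish the refined conifold gap, and deduce that the worldsheet free energy obeys the blowup equations of Nakajima and Yoshioka. For $SU(2)$, the zero-instanton term reduces in four dimensions to the integral that Antoniadis, Florakis, Hohenegger, Narain and Zein Assi obtained from one-loop string amplitudes. The result settles a conjecture of Holmes and Schuler at vanishing Chern--Simons level.
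\end{abstract}

\tableofcontents

\section{Introduction}

Geometric engineering relates $\mathcal N=2$ gauge theory to topological strings on a toric Calabi--Yau threefold $X$. On the line $\epsilon_1+\epsilon_2=0$, the A-model on $X$ reproduces Nekrasov's partition function \cite{Nek,NO,IKP}. The extension away from this line, the \emph{refined topological string}, can be computed from a vertex formalism \cite{IKV}, from an M-theory index \cite{NOm}, or from anomaly equations with prescribed boundary conditions \cite{KW,HK}. None of these starts from an integral over Riemann surfaces. Antoniadis, Florakis, Hohenegger, Narain and Zein Assi \cite{AFHNZ} asked for a twisted two-dimensional theory that does, subject to three requirements:
\begin{enumerate}
\item[(i)] it becomes the ordinary topological string at $\epsilon_1+\epsilon_2=0$;
\item[(ii)] it is a $\sigma$-model that can be solved exactly;
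\item[(iii)] its field theory limit is the Nekrasov partition function.
\end{enumerate}

Their candidate was a series of Heterotic and Type I amplitudes on $K3\times T^2$, for which they verified (iii) for the perturbative part of the $SU(2)$ theory. The same background was later shown to generate the $\Omega$-deformed ADHM action in the point-particle limit \cite{ADHM}. However, the differential equations of these amplitudes contain terms that obstruct their interpretation as topological free energies \cite{Probing}. A Melvin background restores the decoupling of non-BPS states and again gives the perturbative part \cite{Melvin}.

A different candidate, on the Type II side, is due to Brini and Schuler \cite{BS}. It is the A-model on the fivefold $X\times\mathbb C^2$, taken equivariantly with respect to a torus that preserves the holomorphic five-form. They computed it for the resolved conifold. For local $\mathbb P^2$ they obtained the Nekrasov--Shatashvili limit, the anomaly equations and the leading conifold singularity. A vertex formalism is available for special torus actions \cite{Sch}. Holmes and Schuler conjectured that the model equals Nekrasov's function for the $SU(N)$ geometries, and tested this in low genus and degree \cite[Conjecture C]{HS}. To our knowledge, no proof for general $\epsilon_1,\epsilon_2$ was known, even for $SU(2)$.

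In this paper we prove that, for all $N\ge2$ and vanishing Chern--Simons level,
\begin{equation}\label{main}
\boxed{\;\sum_{g\geq0}\sum_{\beta\neq0}e^{\beta\cdot t}\int_{[\Mb_g(X\times\mathbb C^2,\beta)]^{\rm vir}}1\;=\;F^{\rm pert}(a;\epsilon_1,\epsilon_2)+\log Z^{\rm inst}(a,\mathfrak q;\epsilon_1,\epsilon_2)\;}
\end{equation}
with the right-hand side that of the five-dimensional pure $SU(N)$ theory. The notation is fixed in Section \ref{s:review}. Thus the model of \cite{BS} meets (i)--(iii), and (iii) holds with all instantons, at every rank, and before any limit is taken. We make no claim that this model coincides with the physical amplitudes of \cite{AFHNZ}.

The proof has two new steps. The first is the refined conifold gap, predicted in \cite{KW,HK}. Unrefined gap theorems were recently proved in \cite{Brini,FCCZ,CGYZ,xygap}. As in \cite{CGYZ,xygap}, we isolate one universal singular vertex, and as in \cite{xygap} we control it with the $x$--$y$ swap. Here that vertex is a triple Hodge integral depending on both $\epsilon_1$ and $\epsilon_2$. The second step derives the blowup equations from the gap. Such equations were conjectured for refined strings in \cite{GG,HSW}, and their link with modularity, the conifold point and the anomaly equations was explored in \cite{HSW,Sun}. Results for stable pairs and for the Nekrasov--Shatashvili limit appear in \cite{Zhao,FGZ}.

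Section \ref{s:review} reviews both sides of \eqref{main}. Section \ref{s:mirror} solves the worldsheet theory over its whole moduli space, and Section \ref{s:gap} analyses the conifold point. We derive the blowup equations in Section \ref{s:blowup} and solve them in Section \ref{s:nek}. Section \ref{s:concl} lists what remains open. Two appendices contain the facts needed about periods, theta functions and Hodge integrals.

\section{Review of the twisted $\sigma$-model and the gauge theory}\label{s:review}

Throughout we write
\begin{equation}
\hbar=\epsilon_1\epsilon_2,\qquad \sigma=-\epsilon_1-\epsilon_2,\qquad [w]=2\sinh(w/2).
\end{equation}

\subsection{Setup and generating functions}

The fan of $X$ has rays $(1,i,0)$ for $0\le i\le N$, together with $(1,0,1)$ and $(1,N,-1)$. The corresponding divisors are $D_0,\dots,D_N,D_+,D_-$. Each maximal cone is spanned by two consecutive rays of the first kind and one of the last two. Thus $X$ is an $A_{N-1}$ fibration over $\mathbb P^1$ with fibre $D_-$, and its compact divisors $D_1,\dots,D_{N-1}$ are Hirzebruch surfaces. For $N=2$ it is local $\mathbb P^1\times\mathbb P^1$. We set
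\begin{equation}
t=\sum_{i=1}^{N-1}t_iD_i+(m+\ii\pi N)D_-,\qquad a_j=t_{j-1}-t_j,\qquad \mathfrak q=(-1)^Ne^m,
\end{equation}
with $t_0=t_N=0$, so that $\sum_ja_j=0$. Let $a_{ij}=a_i-a_j$. At large radius, $\mathrm{Re}\,a_{ij}\ll0$ for $i<j$.

The torus acts on $\mathbb C^2$ with weights $\epsilon_1,\epsilon_2$. Its parameters on $X$ are $(\sigma,\lambda_1,\lambda_2)$, the sum of the equivariant divisor classes weighted by their rays. The value of the first parameter is the Calabi--Yau condition, while $\lambda=(\lambda_1,\lambda_2)$ is arbitrary. The left-hand side of \eqref{main} is
\begin{equation}\label{GW}
F^{\rm GW}=\sum_{g\ge0}\sum_{\beta\ne0}e^{\beta\cdot t}\int_{[\Mb_g(X,\beta)]^{\rm vir}}\frac{\Lambda(\epsilon_1)\Lambda(\epsilon_2)}{\hbar},\qquad \Lambda(\epsilon)=\sum_i(-1)^ic_i(\mathbb E)\,\epsilon^{g-i},
\end{equation}
where $\mathbb E$ is the Hodge bundle. For $\sigma=0$, Mumford's relation \cite{Mum} turns the integrand into $\hbar^{g-1}$, which is property (i).

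The Newton polygon has primitive edges, so $X$ resolves an isolated singularity and the moduli spaces in \eqref{GW} are compact. Hence the genus $g$ term is $\hbar^{-1}$ times a homogeneous polynomial of degree $2g$ in $\epsilon_1,\epsilon_2,\lambda_1,\lambda_2$. We give these four parameters \emph{weight} one. All identities between free energies, including \eqref{main}, are meant order by order in the weight. We may therefore fix a generic ratio $\epsilon_1/\epsilon_2$.

Constant maps add the term
\begin{equation}\label{Fcl}
F^{\rm cl}=-\frac1\hbar\Big[\frac m2\sum_ja_j^2+\sum_{i<j}\Big(\frac{a_{ij}^3}6+\frac{\sigma^2+\hbar}{12}\,a_{ij}\Big)\Big].
\end{equation}
We have dropped functions of $m$ alone, and a quadratic polynomial at genus zero. The cubic part follows because $\frac12\int_{D_i}t^2$ is the area of the moment polygon of $D_i$, which up to a linear term is
\begin{equation}\label{area}
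\int_{a_i}^{a_{i+1}}\Big(\sum_j|\zeta-a_j|-m\Big)d\zeta .
\end{equation}
The linear part is $-\frac1{24}\int t\,c_4(X\times\mathbb C^2)$, evaluated with $\int_{D_i}c_2(X)=-4$, $\int_{D_i}c_3(X)=4\sigma$ and $\sum_{i<j}a_{ij}=-2\sum_it_i$. We write $F=F^{\rm cl}+F^{\rm GW}=\sum_gF_g$. The prepotential is $\cF=\hbar F_0$, and $Y=\partial^3\cF$ is the Yukawa coupling.

\subsection{The Nekrasov partition function and the blowup equations}

The perturbative free energy is
\begin{equation}\label{pert}
F^{\rm pert}=-\sum_{i<j}\Big(f(a_{ij}+\tfrac\sigma2)+f(a_{ij}-\tfrac\sigma2)\Big),\qquad f(t)=\sum_{d\ge1}\frac{e^{dt}}{d\,[d\epsilon_1][d\epsilon_2]} .
\end{equation}
The instanton part is a sum over $N$-tuples of partitions,
\begin{equation}
Z^{\rm inst}=\sum_{\vec\mu}\mathfrak q^{|\vec\mu|}\prod_{i,j}\prod_{s\in\mu_i}\frac1{[w][-\sigma-w]},\qquad w=a_{ji}-\mathrm{leg}_{\mu_j}(s)\,\epsilon_1+(\mathrm{arm}_{\mu_i}(s)+1)\,\epsilon_2 .
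\end{equation}

For any function $G$, let $G^{(0)},G^{(1)},G^{(2)}$ be its values at the parameters $(\epsilon_1,\epsilon_2)$, $(\epsilon_1,\epsilon_2-\epsilon_1)$ and $(\epsilon_1-\epsilon_2,\epsilon_2)$. If $G$ depends on $\lambda$, we allow three unrelated values of $\lambda$. For a shift vector $\bn$, define
\begin{equation}
\langle G\rangle_\bn=G^{(1)}(t+\epsilon_1\bn)+G^{(2)}(t+\epsilon_2\bn)-G^{(0)}(t).
\end{equation}
We write $\bn=(\bk,\rho)$ when $\bn$ shifts $a$ by $\bk$ and $m$ by $\rho$. With $k_{ij}=k_i-k_j$, direct substitution gives
\begin{equation}\label{clshift}
\langle F^{\rm cl}\rangle_\bn=(m-\sigma\rho)\frac{\bk^2}2+\sum_{i<j}\Big[a_{ij}\Big(\frac{k_{ij}^2}2+\frac{\rho\,k_{ij}}N\Big)-\sigma\,\frac{k_{ij}^3-k_{ij}}6\Big].
\end{equation}
For $\nu\in\mathbb Z+\frac12$ one has
\begin{equation}\label{hyper}
\exp\langle f\rangle_\nu=\prod_{\substack{p,q\ge0\\p+q\le|\nu|-3/2}}\Big(1-e^{\,t+\mathrm{sgn}(\nu)\left((p+\frac12)\epsilon_1+(q+\frac12)\epsilon_2\right)}\Big).
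\end{equation}
Indeed, the coefficient of $e^t$ in $\langle f\rangle_\nu$ vanishes at $\nu=\pm\frac12$. Under $\nu\to\nu+1$ it changes by $(e^{(\nu+1/2)\epsilon_1}-e^{(\nu+1/2)\epsilon_2})/[\epsilon_2-\epsilon_1]$, and the other coefficients follow by rescaling. Since $\langle f(t\mp\frac\sigma2)\rangle_\nu=\langle f\rangle_{\nu\mp1/2}(t\mp\frac\sigma2)$, equation \eqref{hyper} also evaluates $\langle F^{\rm pert}\rangle_\bn$ for integer $k_{ij}$.

Nakajima and Yoshioka \cite[Theorem 2.4]{NY} proved that, for $\rho=-\frac N2,-\frac N2+1,\dots,\frac N2$,
\begin{equation}\label{NY0}
\sum_{\bk\in\mathbb Z^N,\ \sum k_j=0}\frac{\mathfrak q^{\bk^2/2}\,e^{\rho(\bk\cdot a-\sigma\bk^2/2)}}{\prod_w[w]}\,\exp\langle\log Z^{\rm inst}\rangle_\bn=1 .
\end{equation}
We have replaced their factors $1-e^{-w}$ by $[w]$, and their $d$ is $\rho+N/2$. For each ordered pair $i\ne j$ and $p,q\geq0$, the product contains $w=a_{ij}-p\epsilon_1-q\epsilon_2$ if $p+q\le-k_{ij}-1$, and $w=a_{ij}+(p+1)\epsilon_1+(q+1)\epsilon_2$ if $p+q\le k_{ij}-2$.

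By \eqref{hyper}, the factors of $1/\prod_w[w]$ that belong to a pair $i<j$ with $k_{ij}=\nu$ equal
\[
(-1)^{\nu(\nu-1)/2}\,e^{\nu^2a_{ij}/2-\sigma(\nu^3-\nu)/6}
\]
times the contribution of that pair to $\exp\langle F^{\rm pert}\rangle_\bn$. Using \eqref{clshift} and $\sum_{i<j}k_{ij}^2=N\bk^2$, we can rewrite \eqref{NY0} as
\begin{equation}\label{NY}
\sum_\bk\ii^{\sum_{i<j}k_{ij}}\exp\big\langle F^{\rm cl}+F^{\rm pert}+\log Z^{\rm inst}\big\rangle_\bn=1 .
\end{equation}
This is the only property of $Z^{\rm inst}$ that we use to prove \eqref{main}.

\section{Exact solution on the mirror}\label{s:mirror}

\subsection{Periods and frames}

The mirror curve $C_b\subset(\mathbb C^*)^2$ is the zero set of
\begin{equation}
H=1+u_1x+\dots+u_{N-1}x^{N-1}+x^N+y+e^m(-x)^N/y,\qquad b=(u,m)\in M=\mathbb C^N .
\end{equation}
On the complement $M^\circ$ of the discriminant it is smooth, of genus $N-1$, with four punctures. Let $V=\ker dm\subset T_bM$. Each class $\gamma\in H_1(C_b,\mathbb Z)$ defines a closed one-form
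\begin{equation}
d\Pi_\gamma(v)=\frac1{2\pi\ii}\oint_\gamma(\partial_v\log y)\,\frac{dx}x .
\end{equation}
As $v$ runs over $V$, the integrand runs over the holomorphic differentials of the compactified curve.

A \emph{frame} is a set of classes $A_i,B_i$ that project to a symplectic basis of the compactified curve. Its flat coordinates are $t_i=\Pi_{A_i}$ and $m$. They are local coordinates everywhere on $M^\circ$, and $\tau_{ij}=\partial\Pi_{B_i}/\partial t_j$ has positive imaginary part. Appendix \ref{a:periods} describes a large radius frame in which the $t_i$ are those of Section \ref{s:review} and
\begin{equation}\label{special}
2\pi\ii\,d\Pi_{B_i}=-d\big(\partial\cF/\partial t_i\big).
\end{equation}

\subsection{Evaluation of the generating function}\label{s:rules}

Consider the superpotential $W=pH-\sigma\log p-\lambda_1\log x-\lambda_2\log y$ on $(\mathbb C^*)^3$. For $b\in M^\circ$ and generic $\lambda$, it has $r=2N$ nondegenerate critical points (Appendix \ref{a:crit}). Let $W_i$ be the critical values and $\Delta_i$ the Hessians in logarithmic coordinates. Let
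\[
\Xi(z)=\exp\sum_{k\ge1}\frac{B_{2k}\,z^{2k-1}}{2k(2k-1)}
\]
be Stirling's series, with $B_{2k}$ the Bernoulli numbers. We define formal saddle point expansions
\begin{equation}
I_i(z)=\frac{(2\pi z)^{-3/2}}{\Xi(z/\sigma)}\int_ie^{-W/z}\,\frac{dp\,dx\,dy}{pxy}=e^{-W_i/z}\big(\Delta_i^{-1/2}+O(z)\big).
\end{equation}
For vector fields $v,w$ that are constant in flat coordinates, we form three kinds of vectors in $\mathbb C^r[[z]]$:
\begin{equation}\label{U}
U_{1,i}=e^{W_i/z}I_i,\qquad U_{v,i}=-z\,e^{W_i/z}\partial_vI_i,\qquad U_{vw,i}=z^2e^{W_i/z}\partial_v\partial_wI_i .
\end{equation}

Near large radius, the critical points correspond to the fixed points of $X$. Expand the integrand in the monomials that lie outside the cone of a fixed point, and integrate term by term. The result is the restriction of the $I$-function to that point, times the Stirling expansions of three $\Gamma$-functions. By the mirror theorem \cite{Giv1,CCIT}, the integrals therefore solve the equivariant quantum differential equation of $X$ at the point $t$.

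It follows that $U_1(0)$, $U_v(0)$ and $U_{vw}(0)$ are the classes $1$, $v$ and $v\star w$ in the basis of normalized idempotents. It also follows that a single matrix $R(z)$ satisfies
\begin{equation}\label{R}
R(z)\,U(0)=U(z)\quad\text{for all vectors \eqref{U}},\qquad R(z)R(-z)^T=1 .
\end{equation}
The vectors $U(0)$ span $\mathbb C^r$ (Appendix \ref{a:crit}), so \eqref{R} determines $R$. At large radius, $\Xi(z/\sigma)R(z)$ tends to the diagonal matrix $\prod_w\Xi(z/w)$, with $w$ running over the tangent weights at each fixed point. These properties characterize the inverse $R$-matrix in Givental's formula for the higher genus invariants of a toric target \cite{Giv2,Zong}.

Passing to $X\times\mathbb C^2$ multiplies this matrix by $\Xi(z/\epsilon_1)\Xi(z/\epsilon_2)$ and each $\Delta_i$ by $\hbar$. Mumford's formula \cite{Mum} converts the three scalar factors $\Xi$ into Hodge classes. Givental's formula then states that, for $2g-2+n>0$, the derivative $\partial_{v_1}\cdots\partial_{v_n}F_g$ is a sum over stable graphs of genus $g$ with $n$ legs. This holds up to the functions of $m$ dropped in \eqref{Fcl}. Vertices carry a label $i$, and the rules are as follows.
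\begin{itemize}
\item A leg $v$ at a vertex labelled $i$ inserts $U_{v,i}(z)$.
\item An edge between labels $i$ and $j$ inserts
\begin{equation}\label{edge}
E_{ij}(z,w)=\hbar\,\frac{\big(1-R(z)R(w)^T\big)_{ij}}{z+w}.
\end{equation}
\item A vertex of genus $g$ and label $i$, with insertions $f_1,\dots,f_n$, contributes
\begin{equation}\label{vertex}
\frac1{\hbar\,\sigma^g}\sum_{k\ge0}\frac{\Delta_i^{(2g-2+n+k)/2}}{k!}\int_{\Mb_{g,n+k}}\Lambda(\epsilon_1)\Lambda(\epsilon_2)\Lambda(\sigma)\prod_{l=1}^nf_l(\psi_l)\prod_{l=n+1}^{n+k}T_i(\psi_l),
\end{equation}
where $T_i(z)=z\big(U_{1,i}(0)-U_{1,i}(z)\big)$.
\end{itemize}
At each genus this is a finite expression, which gives property (ii).

The relations \eqref{R} persist under analytic continuation, and the graph sum is holomorphic wherever the critical points are nondegenerate. For fixed $\lambda$ they degenerate on a hypersurface in $M^\circ$, but $F_g$ is regular there. Indeed, $F_g$ is a polynomial in $\lambda$ of bounded degree. It is therefore a linear combination of its values at finitely many $\lambda$, and these can be chosen generic for any given $b$. Thus $F_g$ is holomorphic on the universal cover of $M^\circ$, for every $\lambda$. The same interpolation extends statements about polar parts from generic $\lambda$ to all $\lambda$.

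\subsection{Change of frame}

The partition function changes between frames like a wave function \cite{ABK,CI}. We now derive the form of this statement that we need. For $\xi\in T_bM$, which is also given weight one, put
\begin{equation}
\Psi(\xi)=\exp\sum_{2g-2+n>0}\frac1{n!}\,\partial_\xi^nF_g(b).
\end{equation}
Take a second frame, with $A'=\mathsf CB+\mathsf DA$ modulo loops around punctures. Define
\begin{equation}\label{gauss}
\Psi'=\exp\Big(\frac\hbar2S^{ij}\frac{\partial^2}{\partial\xi^i\partial\xi^j}\Big)\Psi,\qquad S=\frac1{2\pi\ii}(\mathsf C\tau+\mathsf D)^{-1}\mathsf C\in\mathrm{Sym}^2V .
\end{equation}
The operator preserves the weight.

Let $\nabla$ be the flat connection of the first frame, and put $\nabla'_vw=\nabla_vw-SY(v,w,\cdot)$. For a class $\gamma$, let $X_\gamma=\sum_i(A_i\cdot\gamma)\,\partial/\partial t_i$, and define $X'_\gamma$ likewise in the second frame. Checking on $A'_i$, $B'_i$ and the puncture loops gives
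\begin{equation}\label{X}
X'_\gamma=X_\gamma-2\pi\ii\,S\,d\Pi_\gamma|_V .
\end{equation}
Equation \eqref{special} says that $\nabla d\Pi_\gamma=\frac{\ii}{2\pi}Y(X_\gamma,\cdot,\cdot)$. By \eqref{X}, the same relation holds for $\nabla'$ and $X'_\gamma$. In particular, $\nabla'$ is the flat connection of the second frame.

The fact that $\Psi$ is built from Taylor coefficients is expressed by
\begin{equation}
\Big(\nabla_v-v\cdot\partial_\xi+\frac{Y(v,\xi,\xi)}{2\hbar}+\partial_vF_1\Big)\Psi=0 .
\end{equation}
Conjugate this by the operator in \eqref{gauss}, and use $\nabla_vS=SY_vS$, where $Y_v=Y(v,\cdot,\cdot)$. One obtains the same equation for $\Psi'$, with $\nabla'$ in place of $\nabla$ and $\partial_vF_1'=\partial_vF_1+\frac12\mathrm{tr}(SY_v)$. Hence $\Psi'$ is built from the Taylor coefficients of a free energy $F'$ in the new flat coordinates, with the same Yukawa coupling. We choose the quadratic part of $\cF'$ so that \eqref{special} holds in the new frame.

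Finally, $F'$ is computed by the rules of Section \ref{s:rules}, with the derivatives in \eqref{U} taken in the new flat coordinates. To see this, let $\mathsf N\alpha=S^{ij}D_i\,(D_j,\alpha)$, where $(\,,)$ is the Poincar\'e pairing. The $D_j$ are compact, so they are orthogonal to $1$ and to all divisors. Hence $\mathsf N^2=0$. The change of coordinates leaves $U_1$ and $U_v$ unchanged and replaces $U_{vw}$ by $U_{vw}-zU_{SY(v,w,\cdot)}$. Therefore $R'=R\,(1-z\mathsf N)$. Each edge acquires the extra term $\hbar S^{ij}U_{D_i}(z)\otimes U_{D_j}(w)$, and summing over these terms is the diagrammatic expansion of \eqref{gauss}.

\section{The conifold point}\label{s:gap}

Let $b_0$ be a generic point of the discriminant. The curve $C_{b_0}$ has exactly one singular point, which is a node \cite[Ch.~1]{GKZ}. Since two of the $2N\ge4$ branch points collide, the node does not disconnect the curve. We choose a frame in which $A_1$ is the vanishing cycle, and normalize $\delta=\Pi_{A_1}$ to vanish on the discriminant.

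The other $A$-cycles can be kept away from the node. A differential on the nodal curve with vanishing $A$-periods has no residue at the node, so it is zero. Hence $(\delta,t_2,\dots,t_{N-1},m)$ are holomorphic coordinates at $b_0$. We work in this frame and omit the primes.

\subsection{The singular saddle}

For generic $\lambda$, one critical point runs to $p=\infty$ as $\delta\to0$. We label it $0$. The others stay finite and nondegenerate (Appendix \ref{a:crit}), so their components of \eqref{U} are regular at $b_0$. Let $\cO$ be the ring of power series in $\delta$ with coefficients holomorphic in the other coordinates. Define
\begin{equation}
\cL=\Big\{\sum_{j\ge1}c_j\,\frac{\delta^j}{\sigma-jz}\ :\ c_j\in\cO\Big\}.
\end{equation}
Equivalently, the coefficient of $\delta^k$ is a rational function of $z$ that vanishes at infinity and whose only poles are simple poles among $\sigma,\sigma/2,\dots,\sigma/k$.

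By the Morse lemma, $H=h+x'y'$ in local coordinates near the node, where $h(b)$ vanishes simply on the discriminant. Write
\[
x^{\lambda_1/z}y^{\lambda_2/z}\,\frac{dx\,dy}{xy}=e^{\varphi(b)/z}\sum_{k,l}J_{kl}\,x'^ky'^l\,dx'dy',
\]
with $J_{kl}$ polynomial in $1/z$. After rescaling $p$ by $1/h$ and $x',y'$ by $h^{1/2}$, the saddle stays nondegenerate at $h=0$. We may therefore expand in $h$ under the integral. The $x',y'$ integrals are Gaussian, and the $p$ integral gives $\Gamma(\sigma/z-k-1)$. With $c=(-\sigma)^{-1/2}$, the result is
\begin{equation}\label{I0}
I_0=c\,\Big(\frac\sigma{eh}\Big)^{\sigma/z}e^{\varphi/z}K,\qquad K=\sum_{k\ge0}\frac{k!\,J_{kk}\,z^k\,h^{k+1}}{(\sigma-z)(\sigma-2z)\cdots(\sigma-(k+1)z)} .
\end{equation}
As $z\to\infty$, $zK$ tends to $\sum_kJ_{kk}|_{z=\infty}(-h)^{k+1}/(k+1)$. Up to sign, this is the integral of $dx\,dy/(2\pi\ii\,xy)$ over the disc bounded by the vanishing cycle, which is $\delta$. We orient $A_1$ so that $zK\to-\delta$.

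Apart from $z=0$, the coefficient of $\delta^k$ in $K$ has only simple poles at $\sigma/j$ with $j\le k$. Differentiation preserves this rule, because
\[
-z\,\partial_\delta\,\delta^{k-\sigma/z}=(\sigma-kz)\,\delta^{k-1-\sigma/z}
\]
cancels the last pole. Multiplication by $e^{W_0/z}$ reduces the exponential prefactors in \eqref{I0} to $e^{O(\delta)/z}$. This affects neither the rule nor the leading behaviour at $z=\infty$. The poles at $z=0$ must then cancel, since the vectors \eqref{U} are power series in $z$.

At large $z$ we find $U_{1,0}\sim-c\delta/z$, $U_{v,0}\to c\,\partial_v\delta$ and $U_{vw,0}=-cz\,\partial_v\partial_w\delta+O(1)$. The term linear in $z$ vanishes \emph{because $\delta$ is a flat coordinate}. This is where the choice of frame enters. We conclude that
\begin{equation}\label{Uzero}
U_{1,0}\in\cL,\qquad U_{v,0}\in c\,\partial_v\delta+\cL,\qquad U_{vw,0}\in\delta^{-1}\cO+\cL,
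\end{equation}
and that
\begin{equation}\label{Tprime}
\widetilde T(z):=\frac{c\,\delta z}{\sigma-z}-z\,U_{1,0}(z)\quad\text{lies in $\cL$ and is }O(\delta^2).
\end{equation}

By Appendix \ref{a:crit}, the vectors $U(0)$ generate $\delta^{-1}\cO\oplus\cO^{r-1}$ over $\cO$. Each column of $R(z)$ is therefore an $\cO$-linear combination of the vectors \eqref{U}. The only possible pole in $\delta$ is the $z$-independent one in \eqref{Uzero}, and $R(0)=1$ excludes it. Thus $R$ is regular at $b_0$, and $R_{0j}\in\cO+\cL$ for all $j$.

It follows that every end of an edge at a vertex labelled $0$ inserts an element of $\cL$. There are two cases.
\begin{itemize}
\item For $j\ne0$, expand $E_{0j}(z,w)$ in $w$. Division by $z+w$ makes each coefficient vanish at $z=\infty$. It creates no pole at $z=0$, because $E_{0j}$ is a power series. Hence each coefficient lies in $\cL$.
\item At order $\delta^k$, the numerator of $E_{00}$ is a combination of $(\sigma-jz)^{-1}(\sigma-j'w)^{-1}$ with $j,j'\ge0$ and $j+j'\le k$. It is divisible by $z+w$, and the quotient vanishes when either variable tends to infinity. The quotient is thus a combination of the same terms with $j,j'\ge1$ and $j+j'\le k$.
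\end{itemize}

\subsection{The gap}

Define the universal conifold vertex
\begin{equation}\label{V}
\cV_g(f_1,\dots,f_n)=\sum_{k\ge0}\frac1{k!}\int_{\Mb_{g,n+k}}\Lambda(\epsilon_1)\Lambda(\epsilon_2)\Lambda(\sigma)\prod_{l=1}^nf_l(\psi_l)\prod_{l=n+1}^{n+k}\frac{-\psi_l^2}{\sigma-\psi_l}.
\end{equation}
By the dilaton equation, \eqref{vertex} depends on $\Delta_0$ and $T_0$ only through $T_0(z)-z\Delta_0^{-1/2}=-zU_{1,0}(z)$. Using \eqref{Tprime}, we can write a vertex labelled $0$ as
\begin{equation}\label{vzero}
\frac1{\hbar\,\sigma^g}\sum_{l\ge0}\frac1{l!}\Big(\frac\sigma{c\,\delta}\Big)^{2g-2+n+l}\,\cV_g(f_1,\dots,f_n,\underbrace{\widetilde T,\dots,\widetilde T}_{l}) .
\end{equation}
The $l$-th term is smaller than the prefactor $\delta^{2-2g-n}$ by $\delta^l$, so the sum converges as a series in $\delta$. In Appendix \ref{a:hodge} we show that, for $n\ge1$ and positive integers $j_1,\dots,j_n$,
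\begin{equation}\label{vanish}
\cV_g\Big(\frac1{\sigma-j_1z},\dots,\frac1{\sigma-j_nz}\Big)=0\qquad\text{if}\qquad j_1+\dots+j_n<2g-2+n .
\end{equation}

In an element of $\cL$, the factor $1/(\sigma-jz)$ comes with at least $\delta^j$. By \eqref{vanish}, a term of \eqref{vzero} is therefore regular as soon as it has at least one insertion and all its insertions lie in $\cL$. For $g\ge2$, the only singular contribution to $F_g$ is then the $l=0$ term of the graph with one vertex and no edges. This gives
\[
F_g=c_g(\epsilon_1,\epsilon_2)\,\delta^{2-2g}+\text{regular},
\]
where $c_g$ depends on neither $X$ nor $\lambda$. For $Y$ and $dF_1$ the vertex has $2g-2+n=1$, and only the constant parts of the legs produce a pole:
\[
Y=-\frac{d\delta^3}\delta+\text{regular},\qquad dF_1=\frac{\epsilon_1^2+\epsilon_2^2}{24\hbar}\,\frac{d\delta}\delta+\text{regular}.
\]

To identify $c_g$, apply Section \ref{s:rules} and the argument above to the resolved conifold. There $H=1+x+y+e^txy$, $r=2$ and $\delta=\pm t$. Its polygon also has primitive edges, and no change of frame is needed, so the argument applies unchanged. For the fibrewise torus action, which is one choice of $\lambda$, its free energy is the function $f(t)$ of \eqref{pert} \cite[Theorem A1]{BS}. The two poles just displayed agree with those of $f$. We have thus proved the refined gap:
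\begin{equation}\label{gap}
\text{in the conifold frame, $F-f(\delta)$ is holomorphic at $b_0$ at every genus.}
\end{equation}

\section{Blowup equations from the worldsheet}\label{s:blowup}

\subsection{The sum over fluxes and its frame independence}

Fix $\kappa\in\mathbb Z/N$ and $\rho\in\mathbb Z+\frac N2$ with $|\rho|\le\frac N2$. The differential $dx/(xy\,\partial_yH)$ has no zeros on $C_b$. For a simple closed curve $\gamma$, let $w(\gamma)$ be its winding number relative to this differential. Let $w_x,w_y$ be the winding numbers of $x$ and $y$ along $\gamma$. Put
\begin{equation}\label{chi}
\chi(\gamma)=-(-1)^{w+w_x+w_y}\,e^{2\pi\ii\kappa w_y/N}.
\end{equation}
By \cite{Johnson}, this extends to $H_1(C_b,\mathbb Z)$ with $\chi(\gamma+\gamma')=(-1)^{\gamma\cdot\gamma'}\chi(\gamma)\chi(\gamma')$. It is preserved by parallel transport in $M^\circ$. All three winding numbers are zero on a vanishing cycle, so $\chi=-1$ there.

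In any frame, choose $\theta_i$ with $e^{2\pi\ii\theta_i}=\chi(B_i)$, and define
\begin{equation}\label{B}
\cB=\sum_\bn e^{-2\pi\ii\sum_i\theta_in_i}\exp\langle F\rangle_\bn .
\end{equation}
The sum is over vectors with $dm(\bn)=\rho$ whose components $n_i=dt_i(\bn)$ satisfy $e^{2\pi\ii n_i}=\chi(A_i)$. In the large radius frame, $\chi(A_j)=e^{2\pi\ii\kappa j/N}$ and $\chi(B_j)=-1$ (Appendix \ref{a:periods}). Taking $\theta_i=\frac12$, we get
\begin{equation}\label{BLR}
\cB=\sum_{k_j\in\mathbb Z-\kappa/N,\ \sum k_j=0}\ii^{\sum_{i<j}k_{ij}}\exp\langle F\rangle_{(\bk,\rho)} .
\end{equation}

Let $\hbar_1=\epsilon_1(\epsilon_2-\epsilon_1)$ and $\hbar_2=\epsilon_2(\epsilon_1-\epsilon_2)$. These satisfy
\[
\frac1{\hbar_1}+\frac1{\hbar_2}=\frac1\hbar,\qquad \frac{\epsilon_1}{\hbar_1}+\frac{\epsilon_2}{\hbar_2}=0,\qquad \frac{\epsilon_1^2}{\hbar_1}+\frac{\epsilon_2^2}{\hbar_2}=-1 .
\]
The part of $\cF$ of degree at most two around $b$ therefore contributes only $-\frac12\cF''(\bn,\bn)$ to $\langle F\rangle_\bn$. In flat coordinates around $b$ we obtain
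\begin{equation}\label{BTheta}
\Psi^{(0)}(\xi)\,\cB(b+\xi)=e^{\langle F_1\rangle_0(b)}\;\Theta\Big[\Psi^{(1)}(\xi+\epsilon_1\bn)\,\Psi^{(2)}(\xi+\epsilon_2\bn)\Big],
\end{equation}
where
\begin{equation}\label{Theta}
\Theta[P]=\sum_\bn e^{-2\pi\ii\sum_i\theta_in_i-\frac12\cF''(\bn,\bn)}\,P(\bn).
\end{equation}
At each weight, the argument of $\Theta$ is a polynomial. Since $\mathrm{Im}\,\tau>0$, we have $\cB=\sum_{k\ge0}\cB_k$, where the weight $k$ part $\cB_k$ is holomorphic on the universal cover of $M^\circ$.

Now change the frame. Appendix \ref{a:theta} shows that $\Theta'\circ\exp(-\frac12S\partial_\bn^2)$ is a nonzero multiple of $\Theta$. For $\xi_1=\xi+\epsilon_1\bn$ and $\xi_2=\xi+\epsilon_2\bn$, one has the identity
\begin{equation}
\hbar_1\,S\partial_{\xi_1}^2+\hbar_2\,S\partial_{\xi_2}^2=\hbar\,S\partial_\xi^2-S\partial_\bn^2 .
\end{equation}
Inserting \eqref{gauss} into \eqref{BTheta} therefore gives
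\begin{equation}\label{covariance}
\Psi'^{(0)}(\xi)\,\cB'(b+\xi)=C(b)\,\exp\Big(\frac\hbar2S\partial_\xi^2\Big)\Big[\Psi^{(0)}(\xi)\,\cB(b+\xi)\Big],
\end{equation}
with $C(b)\ne0$ of weight zero.

If $\cB$ vanishes identically, it is independent of $u$ and we can pass directly to \eqref{GWblowup}. Otherwise, let $k_0$ be its lowest weight. The weight $k_0$ part of \eqref{covariance} gives $\cB'_{k_0}=C\,\cB_{k_0}$. The terms of weight $k_0+1$ that are linear in $\xi$ give $d\cB'_{k_0}=C\,d\cB_{k_0}$. Hence $C$ is constant.

Since $S\in\mathrm{Sym}^2V$, the operator in \eqref{covariance} commutes with functions of $m$. We deduce that
\begin{equation}\label{invariance}
\text{if $\cB_j$ depends only on $m$ for all $j<k$, then }\cB'_k=C\,\cB_k .
\end{equation}

\subsection{Regularity and the large radius limit}

We now show by induction on $k$ that $\cB_k$ depends only on $m$. Assume this for all lower weights.

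Continue $\cB_k$ along any path to a neighbourhood of a generic point $b_0$ of the discriminant. By \eqref{invariance}, it is a constant multiple of $\cB'_k$ in a conifold frame. In that frame $\chi(A_1)=-1$, so $n_1\in\mathbb Z+\frac12$. Write
\[
\exp\langle F'\rangle_\bn=\exp\langle f(\delta)\rangle_{n_1}\,\exp\langle F'-f(\delta)\rangle_\bn .
\]
The first factor is the finite product \eqref{hyper}. The second is holomorphic by the gap \eqref{gap}. Each term of $\cB'_k$ is thus holomorphic at $b_0$. The series converges uniformly on a small circle around $\delta=0$, and hence inside it by the maximum principle.

Every branch of $\cB_k$ therefore extends across the generic points of the discriminant. As $M$ is simply connected, loops around such points generate $\pi_1(M^\circ)$, so $\cB_k$ is single valued. The remaining points have codimension at least two. By Hartogs' theorem, $\cB_k$ is entire on $M$.

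Fix $m$, and consider the tori $|u_i|=e^{Li(N-i)/2}$ as $L\to\infty$. They lie in the large radius region, with $a_{ij}=(i-j)L+O(1)$, and the derivatives of each genus term of $F^{\rm GW}$ tend to zero on them. By \eqref{clshift}, the size of a term in \eqref{BLR} is governed by
\begin{equation}\label{size}
\exp\Big[-L\sum_{i<j}(j-i)\Big(\frac{k_{ij}^2}2+\frac{\rho\,k_{ij}}N\Big)\Big].
\end{equation}
Each inner bracket is non-negative, because $k_{ij}\in\mathbb Z$ and $|\rho|\le N/2$. Their sum grows quadratically in $\bk$. By dominated convergence, $\cB_k$ is bounded on these tori. All their radii tend to infinity, so Cauchy's estimates show that $\cB_k$ is independent of $u$. This completes the induction.

The value of $\cB$ is its limit as $L\to\infty$. We arrive at the worldsheet blowup equations
\begin{equation}\label{GWblowup}
\sum_\bk\ii^{\sum_{i<j}k_{ij}}\exp\langle F^{\rm cl}+F^{\rm GW}\rangle_\bn={\sum_\bk}^{\,\prime}\ \ii^{\sum_{i<j}k_{ij}}\exp\langle F^{\rm cl}\rangle_\bn .
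\end{equation}
Both sums are over $k_j\in\mathbb Z-\kappa/N$ with $\sum_jk_j=0$. The prime restricts to those $\bk$ with $k_{ij}\in\{0,-2\rho/N\}$ for all $i<j$. For $\kappa=0$ only $\bk=0$ remains, and the right-hand side is $1$.

\section{The Nekrasov partition function}\label{s:nek}

At fixed $a$, the free energy $F^{\rm GW}$ is a power series in $\mathfrak q$. Let $F^{\rm fib}(a)$ be its constant term, which counts curves in the fibres of $X\to\mathbb P^1$.

\subsection{Perturbative part}

At lowest order in $e^m$, the equation with $\kappa=0$ gives $\langle F^{\rm fib}\rangle_0=0$. For $\kappa=1$, the shortest vectors are $\hat e_j=e_j-\frac1N\sum_le_l$, where the $e_j$ are the standard basis vectors. Let $a_{\{jl\}}$ denote $a_{jl}$ with its indices put in increasing order. The lowest order of \eqref{GWblowup} is then
\begin{equation}
\sum_{j=1}^Ne^{\rho a_j}\,(-1)^{N-j}\prod_{l\ne j}e^{a_{\{jl\}}/2}\,\exp\langle F^{\rm fib}\rangle_{\hat e_j}=\delta_{\rho,N/2},\qquad \rho=1-\tfrac N2,\dots,\tfrac N2 .
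\end{equation}
This is a Vandermonde system in the $e^{a_j}$. By Lagrange interpolation, the coefficient of $e^{\rho a_j}$ must be $\prod_{l\ne j}[a_{jl}]^{-1}$. The case $\kappa=-1$ gives the same system with $\rho\to-\rho$. Hence
\begin{equation}
\exp\langle F^{\rm fib}\rangle_{\pm\hat e_j}=\prod_{l\ne j}\frac1{1-e^{a_{\{jl\}}}} .
\end{equation}

By \eqref{hyper}, $F^{\rm pert}$ obeys the same relations. The difference $G=F^{\rm fib}-F^{\rm pert}=\sum_{\beta\ne0}G_\beta\,e^{\beta\cdot t}$ therefore satisfies $\langle G\rangle_\bk=0$ for $\bk=0,\pm\hat e_j$. For a fibre class $\beta\neq0$, the function $\beta\cdot t$ is a nonzero linear function of $a$. Choose $j$ for which its value $s$ on $\hat e_j$ is nonzero. Then
\[
G^{(1)}_\beta e^{ls\epsilon_1}+G^{(2)}_\beta e^{ls\epsilon_2}-G^{(0)}_\beta=0,\qquad l=-1,0,1 .
\]
The determinant of this system is nonzero, so $G=0$ and $F^{\rm fib}=F^{\rm pert}$.

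\subsection{Instanton corrections}

Write $\exp(F^{\rm GW}-F^{\rm pert})=1+\sum_{d\ge1}Z_d\,\mathfrak q^d$. For $\kappa=0$, equation \eqref{GWblowup} is now the gauge theory equation \eqref{NY}, with this series in place of $Z^{\rm inst}$. Terms with $\bk\ne0$ carry a positive power of $\mathfrak q$. At order $\mathfrak q^d$ the equation therefore reads
\begin{equation}
Z_d^{(1)}e^{d\rho\epsilon_1}+Z_d^{(2)}e^{d\rho\epsilon_2}-Z_d^{(0)}=\text{an expression in }Z_1,\dots,Z_{d-1}.
\end{equation}
There are $N+1\ge3$ admissible values of $\rho$. As in \cite{NY}, three consecutive values determine $Z_d^{(0)}$. By induction, $Z_d$ equals the $d$-instanton coefficient of $Z^{\rm inst}$ for every $\lambda$. This proves \eqref{main}.

In particular, $F^{\rm GW}$ is independent of $\lambda$, which is the rigidity conjectured in \cite{BS}, for these threefolds. In each curve class, the genus expansion sums to a rational function of $e^{\epsilon_1/2}$ and $e^{\epsilon_2/2}$.

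\subsection{Field theory limit}

Restore the circumference $\ell$ of the circle by $(a,\epsilon_i)\to(\ell a,\ell\epsilon_i)$ and $\mathfrak q=(\ell\Lambda_{\rm YM})^{2N}$. The $d$-instanton terms contain $2Nd$ factors $[\ell w]$. As $\ell\to0$, each term of $Z^{\rm inst}$ thus tends to its four-dimensional counterpart.

In \eqref{pert}, the sum over $d$ becomes an integral. Take $N=2$, $\mu=a_2-a_1$ and $\epsilon_{1,2}=2\ii(\epsilon_+\pm\epsilon_-)$. Then
\begin{equation}
\hbar\,F^{\rm pert}\ \longrightarrow\ (\epsilon_-^2-\epsilon_+^2)\int_0^\infty\frac{ds}s\,\frac{-2\cos(2\epsilon_+s)}{\sin((\epsilon_--\epsilon_+)s)\,\sin((\epsilon_-+\epsilon_+)s)}\,e^{-\mu s},
\end{equation}
order by order in $\epsilon_\pm$, with the usual subtractions at genus zero and one. This is the field theory limit found in \cite{AFHNZ}. It is the zero-instanton, zero-radius part of \eqref{main} at rank one.

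\section{Conclusion}\label{s:concl}

We have shown that the equivariant A-model on $X\times\mathbb C^2$ has the three properties asked of a refined worldsheet theory in \cite{AFHNZ}, and that it gives the entire Nekrasov partition function of pure $SU(N)$ gauge theory. The refined gap and the blowup equations, which are usually imposed as conditions, were derived from the integral over stable maps. Holmes and Schuler identified the same gauge theory function with the K-theoretic stable pair series of $X$ \cite[Theorem D]{HS}. Together with their result, \eqref{main} gives the refined correspondence between stable maps and stable pairs for this family.

Several questions remain. We have not treated a Chern--Simons level or matter fields. The analysis of Section \ref{s:gap} is local at the node and should carry over. However, the estimate \eqref{size} would have to be redone, and polygons with non-primitive edges have further discriminant components. Our argument also relies on a torus that rescales the holomorphic three-form, so it says nothing about compact threefolds. Finally, it would be interesting to know whether the Heterotic amplitudes of \cite{AFHNZ}, or the Melvin background of \cite{Melvin}, map to this twisted model when gravity is decoupled. Equation \eqref{main} would then determine their non-perturbative completion in that limit.

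\appendix

\section{Periods and theta functions}

\subsection{The large radius frame}\label{a:periods}

Write $H=(y-y_+)(y-y_-)/y$ with $|y_+|>|y_-|$. For $0\le j\le N$, take a circle $|x|=\text{const}$ on which the term in $x^j$ dominates $H$. Let $A_j$ and $\tilde A_j$ be its lifts to the sheets $y_+$ and $y_-$. Those with $j=0,N$ surround the four punctures. For $0<j<N$,
\[
\Pi_{A_j}=\frac1{(2\pi\ii)^2}\oint\!\!\oint\log\frac H{x^j}\,\frac{dx\,dy}{xy},
\]
and expanding the logarithm gives the mirror map $t_j$. At the punctures, $d\Pi_{A_0}=d\Pi_{A_N}=0$ and $d\Pi_{\tilde A_0}=d\Pi_{\tilde A_N}=dm$.

Now let $m$ be real and the $u_j$ positive. The polynomial $1+u_1x+\dots+x^N$ has real roots close to $-e^{a_j}$. Between the $j$-th and $(j+1)$-th roots the curve has a real oval $B_j$. It meets $A_j$ once and misses the other $A$- and $B$-cycles.

Up to sign, $2\pi\ii\,\Pi_{B_j}$ is the area $\int\log|y_+/y_-|\,d\zeta$ of the oval, where $x=-e^\zeta$. The integrand approaches that of \eqref{area} exponentially fast away from the endpoints. The two areas thus differ by a bounded amount throughout the real large radius region. By local mirror symmetry \cite{CKYZ,KM}, the periods solve the GKZ system of $X$, whose solutions are spanned by $1$, $m$, $t_i$ and $\partial\cF/\partial t_i$. The only bounded combinations of these are constants. Hence the area equals $\partial\cF/\partial t_j$ plus a constant. The sign in \eqref{special} is fixed by $\mathrm{Im}\,\tau>0$.

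The differential used in \eqref{chi} is $\pm dx/(x(y_+-y_-))$. The winding numbers $(w,w_x,w_y)$ are therefore $(-j,1,j)$ for $A_j$ and $(-j,1,N-j)$ for $\tilde A_j$. For $B_j$ they all vanish, because the differential and the coordinates are real and nonzero along the oval. Thus
\[
\chi(A_j)=e^{2\pi\ii\kappa j/N},\qquad \chi(B_j)=-1,\qquad \chi(\tilde A_0)=\chi(\tilde A_N)=(-1)^N .
\]
Since $\rho\in\mathbb Z+\frac N2$, every puncture loop satisfies
\begin{equation}\label{puncture}
e^{2\pi\ii\,d\Pi_\gamma(\bn)}=\chi(\gamma)\qquad\text{whenever }dm(\bn)=\rho .
\end{equation}

\subsection{Transformation of the theta functional}\label{a:theta}

Consider polynomials times exponentials of linear functions on the affine space $dm(\bn)=\rho$. On these, define
\[
\mathcal T_\gamma=\exp\big(2\pi\ii\,d\Pi_\gamma(\bn)+X_\gamma\cdot\partial_\bn\big).
\]
Since $\tau$ is symmetric, $\mathcal T_{\gamma+\gamma'}=(-1)^{\gamma\cdot\gamma'}\mathcal T_\gamma\mathcal T_{\gamma'}$. We claim that
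\begin{equation}\label{Tinv}
\Theta\circ\mathcal T_\gamma=\chi(\gamma)\,\Theta\qquad\text{for all }\gamma\in H_1(C_b,\mathbb Z).
\end{equation}
For puncture loops this is \eqref{puncture}. For $A_i$ it is the condition defining the range of summation. For $B_i$ it follows from \eqref{special} on shifting $n_i$ by one in \eqref{Theta}. The general case follows because $\chi$ and $\mathcal T$ obey the same composition law.

Equation \eqref{Tinv} determines $\Theta$ up to scale among functionals whose values on exponentials depend holomorphically on the exponent. Indeed, the $A$-conditions make this entire function a Fourier series, and the $B$-conditions fix all its coefficients in terms of one.

Let $\mathcal G=\exp(-\frac12S\partial_\bn^2)$. Then $\mathcal G\,d\Pi_\gamma(\bn)\,\mathcal G^{-1}=d\Pi_\gamma(\bn)-(S\,d\Pi_\gamma|_V)\cdot\partial_\bn$. By \eqref{X}, this gives $\mathcal G\,\mathcal T_\gamma\,\mathcal G^{-1}=\mathcal T'_\gamma$. Hence $\Theta'\circ\mathcal G$ is a nonzero solution of \eqref{Tinv}, and so is a nonzero multiple of $\Theta$.

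\section{Critical points and Hodge integrals}

\subsection{The critical points of the superpotential}\label{a:crit}

Let $\mathcal A$ be the ring spanned by the monomials $p^dx^iy^j$ with $(i,j)$ in $d$ times the Newton polygon, graded by $d$. It is generated in degree one and is Cohen--Macaulay \cite{Hochster}. Its Hilbert series is $P(T)/(1-T)^3$, where $\deg P\le2$ and $P(1)=r$ is twice the area of the polygon. Adjoin a variable $p_0$ of degree one, and let $\Sigma_b\subset\mathrm{Proj}\,\mathcal A[p_0]$ be cut out by
\begin{equation}\label{crit}
pH=\sigma p_0,\qquad p\,x\partial_xH=\lambda_1p_0,\qquad p\,y\partial_yH=\lambda_2p_0 .
\end{equation}

For generic parameters, the points with $p_0\ne0$ lie in the torus, since the boundary orbits require $(\sigma,\lambda_1,\lambda_2)$ to lie in a proper subspace. By Sard's theorem they are nondegenerate critical points of $W$. Genericity is invariant under scaling, so it can be achieved at fixed $\sigma\neq0$.

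The points with $p_0=0$ are common zeros of $H$ and its logarithmic derivatives on the compact toric surface. There are none on the boundary, because $H$ restricts to a binomial on each edge. Thus there are none for $b\in M^\circ$, and for $b=b_0$ there is only the node. The node is a reduced point of $\Sigma_{b_0}$, since it is nondegenerate and $\sigma\ne0$.

In both cases $\Sigma_b$ is a finite complete intersection. Its coordinate ring is Cohen--Macaulay with Hilbert series $P(T)/(1-T)$. It therefore consists of $r$ reduced points, and evaluation at these points maps the elements of degree two onto $\mathbb C^r$.

Modulo \eqref{crit}, the elements of degree one are spanned by $p_0$ and the $\partial_vW$. The vectors $U(0)$ are the values of $1$, $\partial_vW$ and $\partial_vW\partial_wW$ at the critical points, multiplied by $\Delta_i^{-1/2}$. They consequently span $\mathbb C^r$ for $b\in M^\circ$. Near $b_0$, at the point $0$, both $p_0/p$ and $\Delta_0^{-1/2}$ equal $\delta$ times a unit. By Nakayama's lemma, the vectors $U(0)$ then generate $\delta^{-1}\cO\oplus\cO^{r-1}$.

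\subsection{Vanishing of the conifold vertex}\label{a:hodge}

The vertex \eqref{V} contains two more Hodge classes than the integral used in \cite{GLN} for the Euler characteristic of $\mathcal M_{g,n}$. We compute it by topological recursion on $\mathbb P^1$, with
\begin{equation}
\sx=-\epsilon_1\log w-\epsilon_2\log(1-w),\qquad \mathsf y=w .
\end{equation}
The form $d\sx$ has a single zero $w_*$. Put $\phi=1/(w-w_*)$.

By \cite{Eynard,DOSS}, the correlators of such a curve are, up to a nonzero constant,
\begin{equation}\label{DOSS}
\omega_{g,n}\propto\sum_{d_1,\dots,d_n}\int_{\Mb_{g,n}}\Omega_{g,n}\prod_l\psi_l^{d_l}\ \prod_ld\big((-\partial_\sx)^{d_l}\phi(w_l)\big).
\end{equation}
Here $\Omega$ is the rank one Givental class. Its inverse $R$-matrix is the saddle point series of $\int e^{-\sx/z}d\phi$, and its series $1-T(z)/z$ is that of $\int e^{-\sx/z}d\mathsf y$, both normalized to start with $1$.

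Since $\phi\,d\sx\propto dw/(w(1-w))$, these integrals are proportional to the Euler beta functions $\mathrm B(\epsilon_1/z,\epsilon_2/z)$ and $\mathrm B(1+\epsilon_1/z,1+\epsilon_2/z)$. The two series are therefore
\[
\Xi(z/\epsilon_1)\,\Xi(z/\epsilon_2)\,\Xi(z/\sigma)\qquad\text{and}\qquad\Xi(z/\epsilon_1)\,\Xi(z/\epsilon_2)\,\Xi(z/\sigma)\,\frac\sigma{\sigma-z}.
\]
By Mumford's formula, $\Omega$ is a multiple of the triple Hodge class translated by $z\big(1-\frac\sigma{\sigma-z}\big)=-\frac{z^2}{\sigma-z}$. This is the class in \eqref{V}.

Near $w=\infty$, use the local coordinate $\mathsf X=e^{-\sx/\sigma}$, which vanishes like $1/w$. A residue computation gives $\phi=\sum_{j\ge1}\alpha_j\mathsf X^j$, with $\alpha_j$ a nonzero multiple of $\binom{-j\epsilon_2/\sigma-1}{j-1}$. These coefficients do not vanish for generic $\epsilon_1/\epsilon_2$. Since $-\partial_\sx\mathsf X^j=(j/\sigma)\mathsf X^j$, equation \eqref{DOSS} becomes
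\begin{equation}\label{expansion}
\omega_{g,n}\propto\sum_{j_1,\dots,j_n\ge1}\cV_g\Big(\frac1{\sigma-j_1z},\dots,\frac1{\sigma-j_nz}\Big)\prod_l\alpha_{j_l}\,d\mathsf X_l^{j_l}.
\end{equation}

On the other hand, $\mathsf y$ is a global coordinate, so the $x$--$y$ swap gives a closed formula \cite[Proposition 3.1]{ABDKS}. Let $\mathcal S(s)=[s]/s$ and
\[
\hat\sx=-\frac{\epsilon_1}{\mathcal S(\eta\partial_w/\epsilon_1)}\log w-\frac{\epsilon_2}{\mathcal S(\eta\partial_w/\epsilon_2)}\log(1-w).
\]
Then, up to sign, $\omega_{g,n}$ is the coefficient of $\eta^{2g-2+n}$ in
\begin{equation}\label{swap}
\prod_{l=1}^n\Big(\sum_{k\ge0}\Big(d_l\frac1{d\sx_l}\Big)^k\,\mathrm{Coeff}_{s_l^k}\;e^{-s_l\left(\mathcal S(s_l\eta\partial_{w_l})\hat\sx_l-\sx_l\right)}\Big)\sum_\pi\prod_{l=1}^n\frac{dw_l}{w_l-w_{\pi(l)}+\frac\eta2(s_l+s_{\pi(l)})},
\end{equation}
where $\pi$ runs over the $n$-cycles.

Rescale all $w_l\to Lw_l$, at distinct nonzero $w_l$, and let $L\to\infty$. In the exponentials and in the sum over $\pi$, the coefficient of $\eta^k$ is $O(L^{-k})$. The operators $d_l\frac1{d\sx_l}$ do not raise the order in $L$, because $d\sx\sim\sigma\,dw/w$ with $\sigma\ne0$. Hence $\omega_{g,n}=O(L^{2-2g-n})$. A term of \eqref{expansion} is of order $L^{-(j_1+\dots+j_n)}$, so all terms with $j_1+\dots+j_n<2g-2+n$ must vanish. This proves \eqref{vanish} for generic $\epsilon_1/\epsilon_2$, and hence always, since both sides are rational in $\epsilon_1,\epsilon_2$.

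\end{document}
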